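# Frozen regions in cubic ice with domain-wall boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly random ice configurations in a box of $\mathbb Z^3$ whose boundary arrows point inward on the four sides and outward on the top and bottom. We prove that, with probability exponentially close to one, each of the eight corners carries a frozen region filling a positive fraction of the box. This establishes the three-dimensional arctic phenomenon observed numerically by Canals. We also show that the frozen regions follow the vertical edges of the box all the way to their midpoints.

## 1. Introduction

Section 1.1 reviews the arctic phenomenon in dimensions two and three. Section 1.2 contains the model, the results and a sketch of the argument.

### 1.1. Preface

An ice configuration is an orientation of the edges of a lattice with equally many incoming and outgoing arrows at each vertex. This conservation law lets boundary conditions act at macroscopic distances. For square ice with domain-wall boundary conditions, the four corners of the square freeze, and an *arctic curve* separates them from a disordered center. The curve was predicted by Colomo and Pronko [CP] and established by Aggarwal [Ag]; see [BO] for recent work on the full limit shape. It touches the boundary at four *turning points*, whose fluctuations were identified in [Go]. The prototype of these results is the arctic circle theorem for domino tilings [JPS].

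The planar proofs use height functions, ordered families of paths and exact formulas. These tools are not available for ice or dimers on $\mathbb Z^3$. Frozen regions appear in simulations of three-dimensional dimers going back to Randall and Yngve [RY]. Chandgotia, Sheffield and Wolfram proved a large deviation principle for that model. They asked whether freezing can be proved, and what can be said about other divergence-free flow models [CSW, Problems 9.0.12 and 9.0.13]. Kenyon and Wolfram [KW] found limit shapes for multinomial dimers in the limit of large multiplicity, but those shapes have no frozen regions.

For ice on the cubic lattice the question was taken up by Canals [Ca]. He introduced domain-wall boundary conditions on an $L\times L\times L/2$ box and simulated the model up to $L=160$. The data show frozen corners occupying a few percent of the volume. As he notes, they cannot exclude a frozen fraction that tends slowly to zero. We prove that the fraction stays positive.

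### 1.2. Model and results

Write $[m]=\{1,\dots,m\}$. Fix $\kappa\ge2$, and let $\Lambda=[L_1]\times[L_2]\times[H]$, where
$$\frac1{L_1}+\frac1{L_2}=\frac1H,\qquad L_1,L_2\le\kappa H. \tag{1.1}$$
The box simulated in [Ca] has $L_1=L_2=2H$. The third direction is called vertical. An edge of $\mathbb Z^3$ is *interior* if both of its endpoints lie in $\Lambda$, and is a *boundary edge* if exactly one does.

**Definition 1.1.** A *configuration* is an orientation of the interior and boundary edges in which the horizontal boundary edges point into $\Lambda$ and the vertical ones point out of $\Lambda$. It is an *ice configuration* if every vertex of $\Lambda$ has out-degree $3$. We write $\mathbb P$ for the uniform measure on ice configurations.

The equality in (1.1) says that the total flux through the boundary vanishes. Call an edge *vacant* if it points in one of the directions $e_1,e_2,-e_3$, and *occupied* otherwise. The boundary edges on the three faces through the corner $(1,1,1)$ are vacant. A vertex is therefore in the frozen state of that corner when all six of its edges are vacant. The measure $\mathbb P$ is invariant under reflection in the three midplanes of the box, so it suffices to consider this corner.

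**Theorem 1.2.** *For every $\delta\in(0,1/2)$ there are $\varepsilon,c,H_0>0$, depending only on $\delta$ and $\kappa$, such that for $H\ge H_0$*
$$\mathbb P\Big(\text{every edge incident to }\Lambda\cap\big([1,\varepsilon H]^2\times[1,(\tfrac12-\delta)H]\big)\text{ is vacant}\Big)\ge1-e^{-cH}.$$
*In particular, with exponentially high probability a cube of side proportional to $H$ is frozen at each of the eight corners.*

The constant $1/2$ is optimal, since by symmetry a different frozen state occupies the upper half of the same edge. Our second result locates the point where the two states meet. By Lemma 2.1(b) below, there is a height $T$ such that the arrows of the column $\{(1,1)\}\times[H]$ point down below $T$ and up above $T$.

**Theorem 1.3.** *There are $\gamma,H_0>0$, depending only on $\kappa$, such that for $H\ge H_0$*
$$\mathbb P\big(|T-\tfrac{H+1}2|>H^{1-\gamma}\big)\le e^{-\sqrt H/2}.$$

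**Remark 1.4.** The freezing is not forced by the constraints. By Lemma 2.1(a) every interior edge lies on a directed cycle, so it takes both orientations with positive probability. Nor is the whole box frozen in the corner states: by Lemma 2.1(c), exactly a fraction $j/L_1$ of the edges between the planes $v_1=j$ and $v_1=j+1$ is occupied.

**Remark 1.5.** We do not determine the shape of the arctic surface, its fluctuations, or how far it extends along the horizontal edges. Our $\varepsilon$ is far smaller than the simulations suggest.

We now sketch the argument. The occupied edges form directed paths, called strings. Erasing a piece of a string leaves a sink at one end and a source at the other. We bound the number of such configurations using a function $V$ on $\Lambda$, the free energy of a single source. A reflection argument shows that $V$ is monotone up to bounded errors.

Few horizontal edges near a vertical edge of the box are occupied, and this forces $V$ to be steep there. A string that approaches this edge at a low height must, at some scale, have less entropy than the drop of $V$ along it. Such strings are exponentially rare. Weighing the entropy of one path against the response of the rest of the system is also the principle of the tangent method [CS, Ag].

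The steepness estimate averages over many routes. It therefore fails for a string that stays near a single plane parallel to a side face, and these strings are the main difficulty. We treat them by showing that, on every plane close to a side face, $V$ is nearly the potential of a planar ice model with sources and no sinks. The essential external input is an inequality of Anari and Oveis Gharan [AO] for stable polynomials.

### 1.3. Outline of the paper

Section 2 constructs $V$. Section 3 estimates its increments and the entropy of strings. In Section 4 we prove the two theorems, assuming Proposition 4.1, whose proof occupies Section 5.

Throughout, $H$ is large, and $C$ denotes constants that depend only on $\kappa$ and may change from line to line. We write $|\cdot|$ for the $\ell^1$ norm and $\langle\cdot,\cdot\rangle$ for the standard inner product.

## 2. Configurations with charges

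This section compares ice configurations with configurations that violate the ice rule. The outcome is Proposition 2.4.

### 2.1. Strings

The *charge* of a configuration is the function $\alpha(v)=\operatorname{outdeg}(v)-3$ on $\Lambda$. Equivalently, $\alpha(v)$ is the number of occupied edges leaving $v$ minus the number entering $v$. Let $Z(\alpha)$ be the number of configurations with charge $\alpha$, and put
$$Z=Z(0),\qquad G(p,q)=Z(\mathbf 1_q-\mathbf 1_p)/Z .$$
Here $p$ is a sink and $q$ is a source. Reversing a directed path from $p$ to $q$ adds $\mathbf 1_q-\mathbf 1_p$ to the charge.

The occupied edges of an ice configuration split into edge-disjoint paths with steps $-e_1,-e_2,e_3$. As in [JCHM, Ca], we call these paths *strings*, and we fix one such splitting for each configuration. Strings enter through the faces $v_1=L_1$ and $v_2=L_2$ and leave through the top.

**Lemma 2.1.**

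(a) *Ice configurations exist. In each of them, any vertex of $\Lambda$ is joined to any other by a directed path of interior edges. Consequently $G(p,q)>0$ for all $p,q$.*

(b) *Exactly $x_1x_2$ strings meet $[x_1]\times[x_2]\times[H]$.*

(c) *Let $n=L_2-H=L_2H/L_1$. For $0\le j<L_1$, exactly $jn$ edges between the planes $v_1=j$ and $v_1=j+1$ are occupied.*

*Proof.* Put $L_3=H$, and give each edge between the planes $v_i=j$ and $v_i=j+1$ the fractional occupation $j/L_i$. This has the correct boundary values, and by (1.1) it is conserved at every vertex. Integrality of network flows yields an ice configuration.

Let $\emptyset\ne S\subsetneq\Lambda$. The number of interior edges directed out of $S$ equals $3|S|$, minus the number of edges inside $S$, minus the number of outgoing boundary edges at $S$. This holds for every ice configuration and also for the fractional one. For the latter the number is positive, because all interior occupations lie in $(0,1)$. This proves (a).

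A string meeting the box in (b) must leave it through one of its $x_1x_2$ top edges, and all of these are occupied. This proves (b). Thus $jL_2$ strings meet the first $j$ planes. Exactly $jH$ of them enter these planes through the face $v_2=L_2$, which gives (c). $\square$

### 2.2. Two switching inequalities

The first inequality is an ice version of the alternating-path estimates for matchings in [KRS, JSV].

**Lemma 2.2.** *If $\alpha(q)>\beta(q)$, then*
$$Z(\alpha)Z(\beta)\le C\sum_{p:\ \alpha(p)<\beta(p)}Z(\alpha-\mathbf 1_q+\mathbf 1_p)\,Z(\beta+\mathbf 1_q-\mathbf 1_p).$$

*Proof.* Let $\omega,\omega'$ have charges $\alpha,\beta$. Let $\mathcal D$ be the set of edges on which they differ, oriented as in $\omega$. At a vertex $v$, the out-degree of $\mathcal D$ minus its in-degree is $\alpha(v)-\beta(v)$.

A *pairing* at $v$ is a matching of maximal size between the incoming and outgoing edges of $\mathcal D$ at $v$. The number $m_v\ge1$ of pairings depends only on the two degrees. Choose a pairing at every vertex, and give the resulting decorated pair the weight $\prod_vm_v^{-1}$. The total weight of all decorated pairs is $Z(\alpha)Z(\beta)$.

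Start from the first unpaired outgoing edge at $q$, in some fixed order, and follow the pairings. This gives a directed trail without repeated edges. It ends with an unpaired incoming edge at a vertex $p$, so $\alpha(p)<\beta(p)$. Reverse the edges of the trail in both configurations. The new pair has the charges in the statement. The set $\mathcal D$ is unchanged, and at every $v\ne p,q$ the degrees are unchanged and the old pairing is still a pairing.

Fix $p$ and the new pair. A preimage is determined by its pairings and the first edge of its trail. There are at most $C\prod_{v\ne p,q}m_v$ choices for these data, and each preimage has weight at most $\prod_{v\ne p,q}m_v^{-1}$. The preimages therefore have total weight at most $C$. $\square$

The second inequality compares a configuration with its own mirror image. Folding of this kind is used for random currents in [ADTW].

**Lemma 2.3.** *Let $i\in\{1,2,3\}$, let $t\le H/2$ be a positive integer, and let $\theta$ be the reflection $v_i\mapsto2t+1-v_i$. Put $S=\{v\in\Lambda:v_i\le t\}$ if $i\in\{1,2\}$, and $S=\{v\in\Lambda:t<v_3\le2t\}$ if $i=3$. For $q\in S$ and $p\in\Lambda$,*
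$$G(p,q)\le C\,G(p,\theta q)+C\,G(\theta p,\theta q),$$
*where the last term is omitted if $p\notin S$.*

*Proof.* We may assume $p\ne q$. Let $\omega$ have charge $\alpha=\mathbf 1_q-\mathbf 1_p$. On the edges incident to $S$, let $\omega'$ be the mirror image of the restriction of $\omega$ to the edges incident to $\theta S$. Let $\mathcal D$ be the set where $\omega$ and $\omega'$ differ, oriented as in $\omega$.

On the four faces of $S$ perpendicular to the mirror, $\mathcal D$ contains no boundary edge. On the face opposite to the mirror, every edge of $\mathcal D$ points into $S$. For $i\in\{1,2\}$ this is because $\omega$ points inward there, and for $i=3$ it is because $\omega'$ points outward there. At $v\in S$, the out-degree of $\mathcal D$ minus its in-degree is $\alpha(v)-\alpha(\theta v)$. This is positive at $q$ and can be negative only at $p$.

Choose pairings at the vertices of $S$ and follow a trail from $q$ as before. Either the trail leaves $S$ through an edge crossing the mirror, or $p\in S$ and it ends at $p$. In $\omega$, reverse every edge that belongs to the trail or to its mirror image.

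In the first case these edges form a directed trail from $q$ to $\theta q$, so the new charge is $\mathbf 1_{\theta q}-\mathbf 1_p$. In the second case they form directed trails from $q$ to $p$ and from $\theta p$ to $\theta q$, so the new charge is $\mathbf 1_{\theta q}-\mathbf 1_{\theta p}$. In both cases the only change in $\mathcal D$ is the reversal of the trail. The weighted count from Lemma 2.2 completes the proof. $\square$

### 2.3. The potential $V$

Define
$$V(q)=\log\max_{p\in\Lambda}G(p,q).$$
Write $v\succeq w$ if $v_1\ge w_1$, $v_2\ge w_2$ and $v_3\le w_3$. This is the order in which a string can visit two vertices.

**Proposition 2.4.**

(a) *$G(p,q)\le Ce^{V(q)-V(p)}$ for all $p,q\in\Lambda$.*

(b) *$\log Z(\alpha)\le\log Z+\langle V,\alpha\rangle+C|\alpha|\log H$ for every charge $\alpha$.*

(c) *If $v\succeq w$ and all coordinates of $v$ and $w$ are at most $H/2$, then $V(w)\le V(v)+C$.*

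*Proof.* Apply Lemma 2.2 with $\alpha=\mathbf 1_q-\mathbf 1_p$ and $\beta=\mathbf 1_p-\mathbf 1_v$, where $q,v\ne p$. The sum has only one term, and we get
$$G(p,q)G(v,p)\le C\,G(v,q).$$
This is trivially true when $q=p$ or $v=p$. Maximizing over $v$ gives (a).

Lemma 2.2 with $\beta=0$, together with (a), shows that whenever $\alpha(q)>0$,
$$Z(\alpha)\le C|\Lambda|\max_{p:\ \alpha(p)<0}e^{V(q)-V(p)}Z(\alpha-\mathbf 1_q+\mathbf 1_p).$$
Induction on $|\alpha|$ gives (b).

Lemma 2.3 gives $V(q)\le V(\theta q)+C$ for $q\in S$. Within $[1,H/2]$, one such reflection can increase a horizontal coordinate, or decrease the vertical one, by any odd amount. So at most six reflections take $w$ to $v$, which proves (c). $\square$

We refer to (c) as *monotonicity*.

## 3. Estimates for $V$ and for strings

Here we bound from below the drop of $V$ towards a vertical edge, and from above the number of possible strings. Vertices are written $(x,z)$, where $x\in\mathbb Z^2$ is the *column* and $z$ is the height.

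### 3.1. The drop of $V$ near a vertical edge

**Lemma 3.1.** *Let $x$ and $x'=x-e_i$ be columns in $[1,H/2]^2$, and let $1\le z<z+\ell\le H/2$. Let $g$ be the expected number of occupied horizontal edges that touch one of these columns at a height in $[z,z+\ell)$. Then*
$$V(x,z)-V(x',z+\ell)\ge\log\frac{\ell}{1+g}-C.$$

*Proof.* Put $k=\lceil2g\rceil+1$. If $\ell<k$, the claim follows from monotonicity. Otherwise $[z,z+\ell)$ contains $k$ disjoint blocks of $\lfloor\ell/k\rfloor$ consecutive heights. By Markov's inequality, one block $I$ has the following property with probability at least $1/2$: no occupied horizontal edge touches either column at a height in $I$.

On this event the ice rule makes each of $\{x'\}\times I$ and $\{x\}\times I$ a directed path. Let $p$ be the initial vertex of the first and $q$ the final vertex of the second. All horizontal edges between the two point from $x'$ to $x$. So for each $j\in I$ there is a directed path from $p$ to $q$ that changes column at height $j$.

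After this path is reversed, $j$ is the only height in $I$ with an occupied edge between the columns. Hence, given $p$ and $q$, the operation can be undone. Summing over the at most four possible pairs $(p,q)$, we get
$$\sum_{(p,q)}G(p,q)\ge\frac{|I|}2\ge\frac{\ell}{8(1+g)}.$$
By Proposition 2.4(a) and monotonicity, each term is at most $Ce^{V(x,z)-V(x',z+\ell)}$. $\square$

**Proposition 3.2.** *Let $x,y$ be columns in $[1,H/2]^2$ with $x_i\ge2y_i-1$ for $i=1,2$, and put $R=\max(x_1,x_2)$. If $1\le z<z+b\le H/2$, then*
$$V(x,z)-V(y,z+b)\ge|x-y|\log\frac bR-CR.$$

*Proof.* We first choose a route from $x$ to $y$, and then apply Lemma 3.1 along it.

**Step 1.** Let $f(\xi)$ be the expected number of occupied horizontal edges touching the column $\xi$, and put $D=|x-y|\le2R$. We find a path $x=\xi_0,\dots,\xi_D=y$ with steps $-e_1,-e_2$ such that
$$\sum_{j=0}^D\log\big(1+f(\xi_j)/R\big)\le CR. \tag{3.1}$$

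The rectangle with corners $x$ and $y$ has $x_i-y_i+1\ge x_i/2$ columns in direction $i$. If $w$ is the smaller of these two numbers, then $x_1x_2\le2wR$. A string enters and leaves an antidiagonal of the rectangle at most once. By Lemma 2.1(b), the sum of $f$ over any antidiagonal is therefore at most $4wR$.

There is a random path from $x$ to $y$ whose position on each antidiagonal is uniform. For its first $w-1$ steps use Pólya's urn: after $a$ steps of one kind and $a'$ of the other, take the first kind with probability $(a+1)/(a+a'+2)$. Then move parallel to the long side. Finish with $w-1$ steps of the time-reversed urn.

On an antidiagonal with $d$ columns, Jensen's inequality bounds the expectation of $\log(1+f/R)$ by $\log(1+4w/d)$. The sizes $d$ are $1,2,\dots,w,\dots,w,\dots,2,1$. So the expected value of the sum in (3.1) is at most
$$2R\log5+2\sum_{d=1}^w\log(5w/d)\le CR,$$
and some path satisfies (3.1).

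**Step 2.** If $b\le8R$, the proposition follows from monotonicity. Otherwise put $\ell=\lfloor b/(4R)\rfloor$, so that $D\ell\le b/2$. Choose $a$ uniformly from $\{0,\dots,\lfloor b/2\rfloor\}$ and set $z_j=z+a+j\ell$.

Apply Lemma 3.1 to $(\xi_j,z_j)$ and $(\xi_{j+1},z_{j+1})$, and call the corresponding expectation $g_j$. Summing over $j$ and using monotonicity at the two ends gives
$$V(x,z)-V(y,z+b)\ge D\log\ell-\sum_{j=0}^{D-1}\log(1+g_j)-CR.$$
The mean of $g_j$ over $a$ is at most $(2\ell/b)(f(\xi_j)+f(\xi_{j+1}))$, and $2\ell/b\le1/R$. By Jensen's inequality and (3.1), the mean of the sum is at most $CR$. Since $\ell\ge b/(8R)$, the proposition follows. $\square$

### 3.2. Counting strings scale by scale

Put $h=\lfloor H/2\rfloor$ and $R_k=\lfloor2^{-k}H\rfloor$. Fix integers $3\le k_0\le J$ with $2^J\le H$.

**Definition 3.3.** A *skeleton* is a sequence of vertices $p_{k_0}\succeq\dots\succeq p_{J+1}$, written $p_k=(x^k,z_k)$, such that $\max(x^k_1,x^k_2)=R_k$ for $k\le J$ and $z_{J+1}=h$. Its *end column* is $y=x^{J+1}$. The skeleton is *realized* if some string visits all of its vertices. For $k_0\le k\le J$ we put
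$$\Delta_k=z_{k+1}-z_k,\qquad S_k=\sum_{j=k}^J2^{k-j}\Delta_j.$$

Suppose that a string visits a vertex $v$ with $v_1,v_2<R_J$ and $v_3\le h$. Follow it backward to the side where it enters, and forward to height $h$. This gives a realized skeleton with
$$y_1\le v_1,\qquad y_2\le v_2,\qquad z_J\le v_3. \tag{3.2}$$

**Lemma 3.4.** *Fix a skeleton, an index $k_0\le k\le J$, and $\lambda\ge1$ with $S_k\le\lambda2^{-k}H$. The probability that the skeleton is realized is at most*
$$\lambda^{|x^k-y|}\exp\big(V(p_{J+1})-V(p_k)+CR_k\big).$$

*Proof.* Reversing a prescribed occupied path from $p_k$ to $p_{J+1}$ is an injective operation. So such a path is occupied with probability at most $G(p_k,p_{J+1})$. By Proposition 2.4(a), it remains to count the paths through $p_k,\dots,p_{J+1}$.

Put $D_j=|x^j-x^{j+1}|\le2^{1-j}H$ and $\lambda_j=2^{j-k}\lambda$. The number of paths from $p_j$ to $p_{j+1}$ is at most
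$$2^{D_j}\binom{D_j+\Delta_j}{D_j}\le2^{D_j}(1+\lambda_j)^{D_j}(1+\lambda_j^{-1})^{\Delta_j}\le(4\lambda_j)^{D_j}e^{\Delta_j/\lambda_j}.$$
Multiply over $k\le j\le J$ and use
$$\sum_jD_j=|x^k-y|,\qquad\sum_j\frac{\Delta_j}{\lambda_j}=\frac{S_k}\lambda\le2R_k,\qquad\sum_j(j-k+2)D_j\le CR_k.\qquad\square$$

## 4. Proofs of Theorems 1.2 and 1.3

Theorem 1.3 needs only Section 3, so we begin with it.

### 4.1. The turning point

*Proof of Theorem 1.3.* Let $\eta\in(0,1)$ be a small constant, fixed below. Put
$$\gamma=\eta/12,\qquad k_0=\lfloor\tfrac14\log_2H\rfloor,\qquad J=\lfloor\tfrac12\log_2H\rfloor.$$
Suppose that $T<\frac{H+1}2-H^{1-\gamma}$. A string visits $(1,1,T)$. By (3.2), there is a realized skeleton with $y=(1,1)$ for which the numbers $b_k=h-z_k$ satisfy
$$H/2\ge b_{k_0}\ge\dots\ge b_J\ge H^{1-\gamma}/2.$$

Fix any skeleton with these two properties. Since $\Delta_j=b_j-b_{j+1}$ and $b_{J+1}=0$,
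$$\sum_{k=k_0}^J\frac{S_k}{b_k}\le2\sum_{j=k_0}^J\frac{\Delta_j}{b_j}\le2+2\log\frac{b_{k_0}}{b_J}\le2+2\gamma\log H.$$
The left side has at least $\frac13\log H$ terms. So for large $H$ some $k$ satisfies $S_k\le\eta b_k$.

Take $\lambda=\eta b_k2^k/H$. Then $1\le\lambda\le\eta b_k/R_k$ for large $H$. Proposition 3.2 applies because $y=(1,1)$. Combined with Lemma 3.4, it shows that the skeleton is realized with probability at most $\eta^{|x^k-y|}e^{CR_k}$. As $|x^k-y|\ge R_k/2$, we can fix $\eta$ so that this is at most $e^{-R_k}\le e^{1-\sqrt H}$.

There are at most $|\Lambda|^{J}\le e^{C\log^2H}$ skeletons. A union bound and the symmetry $T\mapsto H+1-T$ finish the proof. $\square$

### 4.2. The frozen regions

For a general end column $y$, the hypothesis $x_i\ge2y_i-1$ of Proposition 3.2 can fail. This happens when the string runs parallel to a side face. The next proposition removes the hypothesis at the price of an iterated logarithm.

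**Proposition 4.1.** *Let $r\le R\le H/4$ be positive integers with $Hr\log(H/r)\le R^2$. Let $y\in[r]^2$, and let $x$ be a column with $x_1\ge y_1$, $x_2\ge y_2$ and $\max(x_1,x_2)=R$. If $1\le z<z+b\le H/2$, then*
$$V(x,z)-V(y,z+b)\ge|x-y|\log\frac{b}{R\log(H/R)}-CR.$$

Note that the hypotheses imply $r\le R/4$. The proof is given in Section 5. The loss is affordable because the harmonic series diverges.

*Proof of Theorem 1.2.* Let $\eta\in(0,\delta/2)$ be a small constant, fixed below. Choose, in this order:

- $k_0\ge3$ such that $\eta2^k/k\ge1$ for all $k\ge k_0$;
- $J$ such that $\sum_{k=k_0}^J\eta/k>1$;
- $\varepsilon>0$ such that, for large $H$, the integer $r=\lfloor\varepsilon H\rfloor$ satisfies $r<R_J$ and $Hr\log(H/r)\le R_J^2$.

None of these choices depends on $H$.

If the event in the theorem fails, a string visits a vertex $v$ with $v_1,v_2\le r$ and $v_3\le(\frac12-\delta)H$. By (3.2), there is then a realized skeleton with $y\in[r]^2$ and $h-z_J\ge\delta H/2$.

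Fix any skeleton with these two properties. We have $\sum_kS_k\le2\sum_j\Delta_j\le H$. By the choice of $J$, some $k$ satisfies $S_k\le\eta H/k$. So Lemma 3.4 applies with $\lambda=\eta2^k/k$. Since $\log(H/R_k)\le k$, Proposition 4.1 gives
$$V(p_k)-V(p_{J+1})\ge|x^k-y|\log\frac{\delta2^k}{2k}-CR_k.$$
The skeleton is therefore realized with probability at most
$$(2\eta/\delta)^{|x^k-y|}e^{CR_k},$$
where $C$ depends only on $\kappa$. As $|x^k-y|\ge R_k-r\ge R_k/2$, we can fix $\eta=\eta(\delta,\kappa)$ so that this is at most $e^{-R_k}\le\exp(-2^{-J-1}H)$.

There are at most $|\Lambda|^J$ skeletons, which is polynomial in $H$. The theorem follows with $c=2^{-J-2}$. $\square$

## 5. Analysis near a side face

This section proves Proposition 4.1. Section 5.1 introduces a planar model, Section 5.2 relates it to $V$, and Section 5.3 deduces the estimate.

### 5.1. The planar model

Let $\Pi=[L_2]\times[H]$, with coordinates $(v_2,v_3)$, so that $|\Pi|=nL_1$. Orient the planar boundary edges inward on the two sides and outward on the top and bottom. For $\beta:\Pi\to\mathbb Z$, let $\Psi(\beta)$ count the orientations of the remaining planar edges in which each $w\in\Pi$ has out-degree $2+\beta(w)$. Again $\beta(w)$ is the number of occupied edges leaving $w$ minus the number entering it. If $\Psi(\beta)>0$, then $\sum_w\beta(w)=n$.

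Given a configuration on $\Lambda$, let $\beta_j$ be the planar charge of its restriction to the plane $v_1=j$. Let $\tau_j\in\{0,1\}^\Pi$ indicate the occupied edges between the planes $j$ and $j+1$. Then $\tau_0=0$ and
$$\alpha(j,\cdot)=\beta_j+\tau_{j-1}-\tau_j. \tag{5.1}$$
In an ice configuration $|\tau_j|=jn$, by Lemma 2.1(c).

Put $V_j=V(j,\cdot)$. For $W:\Pi\to\mathbb R$ and $1\le K\le H/2$, define
$$\Phi(W)=\max_{\sigma\in\{0,1\}^\Pi}\big(\log\Psi(\sigma)-\langle W,\sigma\rangle\big),\qquad E_K=HK\log(H/K).$$
We will use that $H\log H$, $HK$ and $Kn\log(eL_1/K)$ are all at most $CE_K$.

A real polynomial is *stable* if it does not vanish when all variables have positive imaginary part. Elementary symmetric polynomials and products of stable polynomials are stable. Setting a variable to zero, or differentiating in a direction with nonnegative entries, gives a stable polynomial or zero; see [Wa]. We need the following result.

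**Theorem 5.1** (Anari and Oveis Gharan [AO]). *Let $P=\sum_SP_S\zeta^S$ and $Q=\sum_SQ_S\zeta^S$ be multiaffine stable polynomials in $\zeta_1,\dots,\zeta_m$ with nonnegative coefficients. For every $u\in[0,1]^m$,*
$$\sum_SP_SQ_S\ \ge\ \prod_{i=1}^mu_i^{u_i}(1-u_i)^{1-u_i}\cdot\inf_{\zeta>0}\frac{P(\zeta)}{\zeta^u}\cdot\inf_{\zeta>0}\frac{Q(\zeta)}{\zeta^u}.$$

It implies that the planes near a side face gain little entropy from having sinks.

**Lemma 5.2.** *Let $1\le K\le H/2$, and let $\tau_0,\dots,\tau_K\in\{0,1\}^\Pi$ satisfy $|\tau_j|=jn$. For every $W:\Pi\to\mathbb R$,*
$$\frac1K\Big(\sum_{j=1}^K\log\Psi(\tau_j-\tau_{j-1})-\langle W,\tau_K\rangle\Big)\le\Phi(W)+CE_K.$$

*Proof.* Put $t=K/H$. In variables $X_w,Y_w$, indexed by $w\in\Pi$, define
$$P=\sum_{\tau,\tau'\in\{0,1\}^\Pi}\Psi(\tau-\tau')X^\tau Y^{1-\tau'},\qquad Q=\prod_{w\in\Pi}\big(Y_w+tX_w+e^{-W(w)}X_wY_w\big).$$

**Step 1.** Both polynomials are stable. A factor of $Q$ divided by $X_wY_w$ has negative imaginary part when $X_w$ and $Y_w$ lie in the upper half-plane, so it does not vanish there.

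To build $P$, give each $w\in\Pi$ six variables, one for each of its edges in $\mathbb Z^3$. A variable records that its edge points into $w$. Take the product over $w$ of the third elementary symmetric polynomial in these variables.

For each edge inside $\Pi$, apply the sum of the derivatives in its two variables, and then set both to zero. This keeps the terms in which the edge has exactly one head. For each planar boundary edge, differentiate in its variable if the edge points inward, and set the variable to zero otherwise. The variables that remain belong to the edges towards $w+e_1$ and $w-e_1$. Calling them $X_w$ and $Y_w$ gives $P$.

**Step 2.** Matching coefficients site by site, we find
$$\sum_SP_SQ_S=(1+t)^{|\Pi|-n}\sum_{\sigma\in\{0,1\}^\Pi}\Psi(\sigma)e^{-\langle W,\sigma\rangle}\le e^{KL_2}|\Pi|^ne^{\Phi(W)}\le e^{\Phi(W)+CE_K}.$$

Let $a=\frac1K\sum_{j=1}^K\tau_j$ and $a'=\frac1K\sum_{j=1}^K\tau_{j-1}$, so that $a-a'=\tau_K/K\ge0$. A sum of nonnegative terms is at least any weighted geometric mean of them. Hence for positive $X,Y$,
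$$P\ge\prod_{j=1}^K\Psi(\tau_j-\tau_{j-1})^{1/K}\,X^aY^{1-a'},\qquad Q\ge t^{|a'|}e^{-\langle W,\tau_K\rangle/K}X^aY^{1-a'}.$$
For the factor of $Q$ at $w$ we used the weights $1-a_w$, $a'_w$ and $a_w-a'_w$.

Apply Theorem 5.1 with $u=(a,1-a')$. Since $|a|,|a'|\le Kn$, we have $t^{|a'|}\ge e^{-CE_K}$. The binary entropy of $\rho\in[0,1]$ is at most $\rho\log(e/\rho)$, which is concave and increasing. So the product in Theorem 5.1 is at least $\exp(-2Kn\log(eL_1/K))\ge e^{-CE_K}$. Taking logarithms gives the lemma. $\square$

### 5.2. The restriction of $V$ to a plane

The next statement is a planar analogue of Proposition 2.4(b). What matters is that it holds for each individual plane, and that the reference charge $\sigma$ is nonnegative.

**Proposition 5.3.** *For every $1\le s\le H/2$ there is $\sigma\in\{0,1\}^\Pi$ with $\Psi(\sigma)>0$ such that, for all $\beta:\Pi\to\mathbb Z$,*
$$\log\Psi(\beta)\le\log\Psi(\sigma)+\langle V_s,\beta-\sigma\rangle+CE_s+C|\beta|\log H.$$

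*Proof.* The first two steps apply Proposition 2.4(b) to rearranged ice configurations. The third combines them.

**Step 1.** We show that
$$\log\Psi(\beta)-\langle V_s,\beta\rangle\le\Phi(V_1)+C|\beta|\log H. \tag{5.2}$$
We may assume $\Psi(\beta)>0$, so that $|\beta|\ge n$. Let $\tau$ be the most likely value of $\tau_1$. Its probability is at least $|\Pi|^{-n}$.

Take an ice configuration with $\tau_1=\tau$ and delete its first plane. Shift the planes $2,\dots,s$ and the edge sets $\tau_2,\dots,\tau_s$ by $-e_1$. Put any planar configuration of charge $\beta$ in position $s$, and keep $\tau_s$ between the planes $s$ and $s+1$. The new plane thus has $\tau_s$ on both sides. If $s=1$, simply replace the first plane.

By (5.1), the new charge is $-\tau$ on plane $1$ plus $\beta$ on plane $s$. We obtain at least $Z|\Pi|^{-n}\Psi(\beta)/\Psi(\tau)$ distinct configurations. Proposition 2.4(b) now bounds the left side of (5.2) by $\log\Psi(\tau)-\langle V_1,\tau\rangle+C|\beta|\log H$, as required.

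**Step 2.** We show that for $1\le K\le H/2$,
$$A_K:=\frac1K\sum_{j=1}^K\Phi(V_j)\le\Phi(V_{K+1})+CE_K. \tag{5.3}$$
Fix the most likely value of $(\tau_1,\dots,\tau_K)$. Its probability is at least $\prod_{j\le K}\binom{nL_1}{jn}^{-1}\ge e^{-CKE_K}$. Let $\sigma_j$ attain the maximum in $\Phi(V_j)$.

In an ice configuration with this value of $(\tau_1,\dots,\tau_K)$, make all edges of $\tau_1,\dots,\tau_K$ vacant. For each $j\le K$, replace plane $j$ by any planar configuration of charge $\sigma_j$. The new charge is $\sigma_j$ on plane $j\le K$ and $-\tau_K$ on plane $K+1$, so its norm is $2Kn$. The number of configurations obtained is at least
$$Ze^{-CKE_K}\prod_{j=1}^K\frac{\Psi(\sigma_j)}{\Psi(\tau_j-\tau_{j-1})}.$$
Proposition 2.4(b) gives
$$\sum_{j=1}^K\Phi(V_j)\le\sum_{j=1}^K\log\Psi(\tau_j-\tau_{j-1})-\langle V_{K+1},\tau_K\rangle+CKE_K,$$
and Lemma 5.2 yields (5.3).

**Step 3.** Since $(K+1)A_{K+1}=KA_K+\Phi(V_{K+1})$, inequality (5.3) implies $A_K\le A_{K+1}+CE_K/(K+1)$. For $s\ge2$, sum this over $K\le s-2$ and use (5.3) once more:
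$$\Phi(V_1)=A_1\le\Phi(V_s)+CE_{s-1}+CH\sum_{K\le s}\log\frac HK\le\Phi(V_s)+CE_s.$$
The resulting bound is trivial for $s=1$. Insert it in (5.2), and let $\sigma$ attain the maximum in $\Phi(V_s)$. $\square$

### 5.3. The drop of $V$ within a plane

**Lemma 5.4.** *Let $1\le s\le H/2$, $1\le a<R\le H/4$ and $1\le z<z+b\le H/2$ be integers. Then*
$$V_s(R,z)-V_s(a,z+b)\ge(R-a)\log\frac b{R\log(H/R)}-CR-\frac{CE_s}R.$$

*Proof.* Denote the left side by $F$, and put
$$D=R-a,\qquad m=\lceil R\log(H/R)\rceil,\qquad\ell=\lfloor b/(3m)\rfloor.$$
Then $R\le m\le CH$. If $\ell=0$, the claim follows from monotonicity, so assume $\ell\ge1$. Let $\sigma$ be given by Proposition 5.3, and let $U=[a,R]\times[z,z+b]$. We empty this rectangle and then fill it with $m$ new paths.

**Step 1.** Take a planar configuration with charge $\sigma$. Since $\sigma\ge0$, its occupied edges split into edge-disjoint directed paths that all leave through the top. Those meeting $U$ leave through the first $R$ top edges, so there are at most $R$ of them.

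Make every edge with both endpoints in $U$ vacant. This erases at most $R$ segments. A segment from $v$ to $w$ changes the charge by $\mathbf 1_w-\mathbf 1_v$. By monotonicity, the pairing of the charge with $V_s$ increases by at most $CR$ in total.

The original configuration is determined by the result and the set of erased horizontal edges, because $\sigma$ then determines the vertical edges from the bottom up. That set consists of at most $R^2$ out of at most $RH$ edges. So each result has at most $(eH/R)^{R^2}$ preimages.

**Step 2.** For $0\le j<3m$, let $B_j=[z+j\ell,z+(j+1)\ell)$. For each $0\le k<m$, insert an occupied path from the lowest height of $B_{2k}$ in the column $v_2=R$ to the highest height of $B_{2k+D-1}$ in the column $v_2=a$. Its $i$-th horizontal step, for $0\le i<D$, may be taken at any height in $B_{2k+i}$.

In every column, different paths use different blocks, so the paths are disjoint. There are $\ell^{mD}$ choices, and they give distinct configurations. By monotonicity, each path increases the pairing of the charge with $V_s$ by at most $F+C$.

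**Step 3.** The final charge is determined by the endpoints of the erased segments, so it takes at most $H^{CR}$ values. Hence some $\beta$ satisfies $|\beta|\le CH$ and
$$\Psi(\beta)\ge\Psi(\sigma)\,\ell^{mD}(eH/R)^{-R^2}H^{-CR},\qquad\langle V_s,\beta-\sigma\rangle\le mF+Cm.$$
Proposition 5.3 gives
$$mD\log\ell-R^2\log(eH/R)\le mF+Cm+CE_s.$$
Divide by $m$. The lemma follows because $R^2\log(eH/R)\le2mR$ and $\ell\ge b/(12R\log(H/R))$. $\square$

*Proof of Proposition 4.1.* If $x_i\ge2y_i-1$ for both $i$, then Proposition 3.2 gives a stronger bound. Otherwise, since our assumptions are symmetric in the two horizontal directions, we may suppose that $x_1<2r$. As $r\le R/4$, we then have $x_2=R$.

Apply Lemma 5.4 with $s=x_1$ and $a=y_2$. Here $E_s\le2Hr\log(H/r)\le2R^2$. Using monotonicity to pass from the column $(x_1,y_2)$ to $y$, we obtain
$$V(x,z)-V(y,z+b)\ge(x_2-y_2)\log\frac b{R\log(H/R)}-CR.$$
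The remaining term satisfies
$$(x_1-y_1)\log\frac b{R\log(H/R)}\le2r\log\frac Hr\le\frac{2R^2}H\le R,$$
so it can be absorbed into $CR$. This proves Proposition 4.1 and completes the proof of Theorem 1.2. $\square$
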